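# Sharp stability of the entropy–volume inequality on length spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the Besson–Courtois–Gallot inequality, and its equality case in degree one, to all compact length spaces of finite volume. We also prove a remainder term of optimal order: the volume deficit controls the square of a Gromov–Wasserstein distance to the locally symmetric manifold. No curvature, diameter or regularity hypothesis is made. The estimate is new even for smooth metrics, where it answers a question of A. Song.

## 1. Introduction

Throughout, $M=Y/\Gamma$ is a closed, connected, negatively curved locally symmetric manifold of dimension $n\ge3$ and volume $V$. Its maximal sectional curvature is $-1$. The entropy of $Y$ is $h_0=n+k-2$, where $k=1,2,4,8$ in the real, complex, quaternionic and Cayley cases. In every case $h_0\ge 2k$.

### Previous results

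Besson, Courtois and Gallot [BCG] proved that a map $f:Z\to M$ of closed oriented Riemannian $n$-manifolds satisfies $h^n\operatorname{Vol}(Z)\ge|\deg f|\,h_0^nV$, where $h$ is the volume entropy of $Z$. They also determined the equality case. Ruan [Ru] completed the Cayley case.

For real hyperbolic $M$ and a homotopy equivalence $f$, Storm [St] proved the inequality for "almost everywhere Riemannian" spaces, and rigidity for "convex Riemannian amalgams". Connell, Dai, Núñez-Zimbrón, Perales, Suárez-Serrato and Wei [C+] proved the inequality and a rigidity theorem for noncollapsed RCD spaces without boundary. Extending [BBCG], they also obtained qualitative stability under Ricci curvature and diameter bounds.

The strongest stability theorem I know without curvature bounds is due to Song [So]. Let $g_i$ be smooth metrics on $M$ with volume $V$ and entropy tending to $h_0$. Song removes sets of small volume and boundary area, and measures distances along paths avoiding these sets. He proves that the resulting spaces converge to $M$ in the measured Gromov–Hausdorff topology. The proof is by compactness and gives no rate. He asks whether the spaces $(M,g_i)$ themselves converge in the Gromov–Prokhorov topology. The related quantitative results in [GKL, Bu] assume negative curvature.

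### Setting

Let $Z$ be a compact length space with $\mathcal H^n(Z)<\infty$, and let $f:Z\to M$ be continuous.

**Topology.** Call $f$ *essential* if every map homotopic to it is onto. Homotopy equivalences are essential, as one sees from $H_n(\,\cdot\,;\mathbb Z/2)$. Put
$$N(f)=\inf\Big\{\frac1V\int_M\#g^{-1}(y)\,dy:\ g\simeq f,\ g\text{ Lipschitz}\Big\}.$$
Then $N(f)\ge1$ for essential maps, and $N(f)\ge|\deg f|$ for maps of closed oriented Riemannian manifolds.

We assume that $f$ is onto on $\pi_1$. For essential maps this costs only a finite cover of $M$. Indeed, lift $f$ to the cover corresponding to $f_*\pi_1Z$. If the lift were homotopic to a nonsurjective map, it could be pushed into the $(n-1)$-skeleton, and so could $f$. Hence the lift is essential and the cover is compact.

**Entropy.** Let $X\to Z$ be the $\Gamma$-cover pulled back from $Y\to M$, with its length metric. Fix $o\in X$ and set
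$$h=\limsup_{R\to\infty}R^{-1}\log\#\{\gamma\in\Gamma:d(o,\gamma o)\le R\}.$$
Every continuous equivariant map $X\to Y$ is a quasi-isometry and descends to a map homotopic to $f$. In particular $0<h<\infty$. When $\mathcal H^n(Z)>0$, the number $h$ is the volume growth entropy of $X$. It is at most that of the universal cover, if the latter exists. We denote a map and its equivariant lift by the same letter.

**Volume.** The space $Z$ is the disjoint union of an $n$-rectifiable set and a purely $n$-unrectifiable set. By Kirchheim [Ki], the rectifiable part is covered, up to a null set, by countably many disjoint bi-Lipschitz images of compact subsets of $\mathbb R^n$. In these charts the metric has a differential almost everywhere, which is a norm $\|\cdot\|$.

Let $|\cdot|\ge\|\cdot\|$ be the Euclidean norm whose unit ball is the John ellipsoid of $\|\cdot\|$. Define $\operatorname{Vol}$ to be the Riemannian measure of $|\cdot|$ on the rectifiable part (Ivanov's inscribed Riemannian volume [Iv]), and $\mathcal H^n$ on the rest. Then $\mathcal H^n\le\operatorname{Vol}\le n^{n/2}\mathcal H^n$.

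Whenever the tangent norms are Euclidean, $\operatorname{Vol}=\mathcal H^n$. This includes Storm's spaces, Riemannian polyhedra, Alexandrov spaces and noncollapsed RCD spaces.

**Distance.** We use a truncated Gromov–Wasserstein distance (compare [Me]):
$$\Delta(Z,M)^2=\inf_\pi\iint\min\{1,|d(z,z')-d(y,y')|\}^2\,d\pi(z,y)\,d\pi(z',y').$$
Here $\pi$ runs over couplings of the normalized volume measures.

### Results

**Theorem A.**

1. We have $h^n\operatorname{Vol}(Z)\ge N(f)\,h_0^nV$.

Suppose now that $f$ is essential and that $Z$ is scaled so that $h\le h_0$.

2. There is $c(M)>0$, depending only on $M$, such that
$$\operatorname{Vol}(Z)\ \ge\ V+c(M)\,\Delta(Z,M)^2 .$$
3. We have $\operatorname{Vol}(Z)=V$ if and only if there is an equivariant isometric embedding $Y\to X$ whose image has full measure. If $\operatorname{Vol}$ has full support, this means that $f$ is homotopic to an isometry.
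4. For every $M$, the exponent $2$ in (2) cannot be lowered, even for smooth metrics on $M$.

**Corollary.** Every Riemannian metric $g$ on $M$ of volume $V$ satisfies
$$\Delta((M,g),M)\le C(M)\,(h(g)-h_0)^{1/2}.$$
In particular, Song's question has a positive answer.

If $M$ is real hyperbolic and $Z$ is an $n$-dimensional Alexandrov space of curvature $\ge-1$, then $h\le h_0$ automatically. So (2) also adds a remainder term to Storm's volume inequalities for Alexandrov spaces, cone-manifolds and doubles of compact convex cores.

Part (2) rests on an estimate that is uniform in both the manifold and the length scale. Let $\lambda$ be the Liouville probability measure on $SM$, and let $c_v$ be the geodesic with initial vector $v$. Put $\omega(s)=\min\{|s|,s^2\}$.

**Theorem B.** There is $C=C(n)$ with the following property. Suppose that $f$ is essential, $h\le h_0$, and $\operatorname{Vol}(Z)\le(1+\delta)V$ with $\delta>0$. Then there are a Lipschitz map $\Phi\simeq f$ and a compact set $E\subset M$ such that each $y\in E$ has exactly one preimage $\sigma(y)$, and
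$$\operatorname{vol}(M\setminus E)+\|\operatorname{Vol}-\sigma_*\operatorname{vol}\|_{TV}\le C\delta V.\tag{1.1}$$
For $t>0$ let $\Omega_t=\{v:c_v(0),c_v(t)\in E\}$. For $v\in\Omega_t$, lift $c_v$ to $Y$ and put $D_t(v)=d_X(\sigma c_v(0),\sigma c_v(t))$. Then, for every $t>0$,
$$\int_{\Omega_t}\omega\Big(\frac{D_t}{t}-1\Big)\,d\lambda\le C\delta.\tag{1.2}$$

**Scope.** When the tangent norms are not Euclidean, I do not claim these results with $\mathcal H^n$ in place of $\operatorname{Vol}$. Rigidity and stability are asserted only for the degree-one bound. In higher degree they fail for singular spaces, since a branched cover with the pulled-back metric gives equality in A(1).

**Method.** Part A(1) combines the barycenter calculation of [BCG] with a theorem of Bate and Weigt. The main new step is the proof of (1.2). Preimages of geodesics are on average too long by a factor of at most $1+C\delta$. If they could be shortened on average by more than this, the entropy would exceed $h_0$.

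Lifting curves through a barycenter map appears in [So]. The comparison of entropy with average stretch goes back to Katok and Knieper [Ka, Kn]. We also need a modified barycenter in dimension three (§4) and an argument excluding distant shortcuts (§6).

Unless stated otherwise, positive constants $c,C$ depend only on $n$.

## 2. The natural map

In §§2–4 we assume $h<h_0$. Fix $y_0\in Y$. Let $B_\theta$, for $\theta\in\partial Y$, be the Busemann functions vanishing at $y_0$. Let $\nu_\gamma$ be the visual probability measure seen from $\gamma y_0$. For $x\in X$ set
$$p_\gamma(x)=\frac{e^{-h_0d(x,\gamma o)}}{\sum_{\gamma'}e^{-h_0d(x,\gamma'o)}},\qquad \mu_x=\sum_\gamma p_\gamma(x)\nu_\gamma .$$
Then
$$p_\gamma(x')\le e^{2h_0d(x,x')}p_\gamma(x),\tag{2.1}$$
so $p:X\to\ell^1(\Gamma)$ is $C$-Lipschitz. Write $\mathbb E$ for expectation over pairs $(\gamma,\theta)$ with law $p_\gamma(x)\,d\nu_\gamma(\theta)$.

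The function $y\mapsto\mathbb E B_\theta(y)$ is proper and has positive definite Hessian [BCG, Appendix A]. Let $F(x)$ be its minimum point. By the implicit function theorem, $F(x)$ is a smooth function of $p(x)\in\ell^1$. Thus $F$ is equivariant and Lipschitz.

At $F(x)$, put
$$u=\nabla B_\theta,\qquad H=\mathbb E[u\otimes u],\qquad K=\mathbb E[\operatorname{Hess}B_\theta].$$
Then $\mathbb Eu=0$, $H>0$ and $\operatorname{tr}H=1$. Recall that
$$\operatorname{Hess}B_\theta=I-u\otimes u+Q_u,$$
where $Q_u$ is the orthogonal projection onto the $(k-1)$-dimensional space of directions having curvature $-4$ with $u$.

The next lemma is a version of the estimates in [BCG, Appendix B]. We give a proof that covers all $Y$ at once.

**Lemma 1.** We have $|nK/h_0-I|\le C|nH-I|$ and
$$q:=\frac{\det(nH)^{1/2}}{\det(nK/h_0)}\le\exp(-c|nH-I|^2).$$

*Proof.* Let $t_i$ be the eigenvalues of $H$, with orthonormal eigenvectors $e_i$. Put
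$$\alpha=-\sum\log(nt_i)\ge0,\qquad\beta=-\sum\log\frac{n(1-t_i)}{n-1}.$$
We first show that
$$\alpha-(n-1)\beta\ge c|nH-I|^2.\tag{2.2}$$
The left side is $\log(P_*/P)$, where $P=\prod t_i(1-t_i)^{1-n}$ and $P_*$ is its value at the center of the simplex.

On the line $(t,\dots,t,1-(n-1)t)$ we have
$$P=(n-1)^{1-n}(1-(n-1)t)(1-t)^{-(n-1)^2}.$$
Its logarithmic derivative has the sign of $(n-2)(1-nt)$. So the center is the unique maximum on this line, and $P_*>(n-1)^{1-n}$. At boundary points other than vertices, $P$ tends to zero. At a vertex, the AM–GM inequality gives $\limsup P\le(n-1)^{1-n}$. Hence $P$ attains its maximum in the interior.

Let $g(t)=\log t-(n-1)\log(1-t)$. At a maximum all $g'(t_i)$ agree. Since $g'$ is strictly convex, the $t_i$ take at most two values. If they take two, then $g''>0$ at the larger one, which can therefore occur only once. So every maximum lies on a line as above, and must be the center. This maximum is nondegenerate because $g''(1/n)<0$. Together with the boundary bound, this proves (2.2).

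If $k=1$, then $K=I-H$. Suppose $k>1$. The operator $-R(\cdot,u)u=I-u\otimes u+3Q_u$ is quadratic in $u$. Hence $\mathbb EQ_u$ is a linear function of $H$, namely $\mathcal Q=\sum t_iQ_{e_i}$. By isotropy, $\sum Q_{e_i}=(k-1)I$. This gives the first assertion.

If $(e'_j)$ is an orthonormal eigenbasis of $\mathcal Q$, the matrix $\langle Q_{e_i}e'_j,e'_j\rangle/(k-1)$ is doubly stochastic. Concavity of $\log$ gives $\det(\mathcal Q/(k-1))\ge\det H$. Since $K=I-H+\mathcal Q$, concavity of $\log\det$ gives
$$\log\det(nK/h_0)\ge-\frac{(n-1)\beta+(k-1)\alpha}{h_0}.$$
This also holds for $k=1$. Therefore
$$-h_0\log q\ge(h_0/2-k)\alpha+\alpha-(n-1)\beta.$$
Now use $h_0\ge2k$ and (2.2). ∎

Call $x$ *regular* if it is a density point of its chart at which the metric and all the functions $d(\cdot,\gamma o)$ are differentiable relative to the chart. Almost every point of the rectifiable part is regular.

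At a regular point use the Euclidean norm $|\cdot|$, and let $\xi=\xi_\gamma$ be the gradient of $d(\cdot,\gamma o)$. Since $\|\cdot\|\le|\cdot|$, we have $|\xi|\le1$. By (2.1) and dominated convergence, $p$ is differentiable there, with
$$\nabla p_\gamma=-h_0p_\gamma(\xi_\gamma-\mathbb E\xi).\tag{2.3}$$
Put $J=|\det dF|$ at regular points, and $J=0$ elsewhere.

**Lemma 2.** We have $J\le1$. There is $\eta_0=\eta_0(n)\in(0,1)$ such that, wherever $J\ge1-\eta_0$, we have $H\le I/2$ and
$$|dF^{-1}-O^{-1}|^2+\mathbb E|\xi-dF^Tu|^2\le C(1-J)\tag{2.4}$$
for some linear isometry $O$.

*Proof.* Differentiating $\mathbb Eu=0$ gives $K\,dF=h_0A$, where $Aw=\mathbb E[\langle\xi,w\rangle u]$. Put $S=A^TH^{-1}A$ and $\zeta=\xi-A^TH^{-1}u$. Then
$$\operatorname{tr}S+\mathbb E|\zeta|^2=\mathbb E|\xi|^2\le1,\qquad J=q\det(nS)^{1/2}.$$
The eigenvalues of $nS$ lie in $[0,n]$, where $\log s\le s-1-c(s-1)^2$. With Lemma 1, this gives $J\le e^{-c\Theta}$ for
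$$\Theta=|nH-I|^2+|nS-I|^2+\mathbb E|\zeta|^2.$$
Since $\Theta\le C$, we get $\Theta\le C(1-J)$.

When $\Theta$ is small, $H\le I/2$ and $O=H^{-1/2}AS^{-1/2}$ is an isometry. Both $dF=h_0K^{-1}A$ and $H^{-1}A$ are within $C\sqrt\Theta$ of $O$. This proves (2.4). ∎

We call the points where $J\ge1-\eta_0$ *good*.

## 3. Proof of Theorem A(1)

We use the following result [BW, Theorem 1.2], first proved in [Ba] under a density hypothesis. It is needed only when $Z$ is not rectifiable.

> Let $S$ be a purely $n$-unrectifiable subset of a complete metric space, with $\mathcal H^n(S)<\infty$. Among the bounded $1$-Lipschitz maps $g$ to $\mathbb R^m$, those with $\mathcal H^n(g(S))=0$ are dense in the uniform norm.

We claim that
$$\int_ZJ\,d\operatorname{Vol}\ge N(f)V.\tag{3.1}$$
Embed $M$ in some $\mathbb R^m$, with a Lipschitz retraction $\Pi$ from a tubular neighborhood. Let $L>0$ be a Lipschitz constant for $F:Z\to\mathbb R^m$.

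Given $\eta>0$, choose compact subsets $Z_1$ of the rectifiable part and $Z_2$ of the unrectifiable part with $\mathcal H^n(Z\setminus(Z_1\cup Z_2))<\eta$. Choose a Lipschitz function $\chi:Z\to[0,1]$ equal to $0$ on $Z_1$ and $1$ on $Z_2$. Take an $L$-Lipschitz map $g$ with $\mathcal H^n(g(Z_2))=0$, and put
$$F'=\Pi\big((1-\chi)F+\chi g\big).$$
If $g$ is close enough to $F$, then $F'$ is defined, is homotopic to $f$, and is $L'$-Lipschitz with $L'=2L\operatorname{Lip}\Pi$. It equals $F$ on $Z_1$, and $F'(Z_2)$ is null. The area formula on $Z_1$, and [Fe, 2.10.25] on the remainder, give
$$N(f)V\le\int_M\#F'^{-1}(y)\,dy\le\int_{Z_1}J\,d\operatorname{Vol}+L'^n\eta .$$
Letting $\eta\to0$ proves (3.1).

Since $J\le1$, we have $\operatorname{Vol}(Z)\ge N(f)V$ whenever $h<h_0$. Rescaling so that $h\uparrow h_0$ proves A(1). ∎

## 4. Controlling the map on the bad set

The Lipschitz constant of $F$ has no a priori bound. The following substitute will be enough.

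**Proposition 3.** Let $G\subset Z$ be a nonempty compact set of good points. There are a Lipschitz map $\Phi\simeq f$, equal to $F$ on $G$, and a number $r_0>0$ with the following property. For $0<r\le r_0$, the image of any set of diameter at most $r$ is covered by balls of radii $r_i\le Cr$ with
$$\sum r_i^{n-1}\le Cr^{n-1}.$$
Only $r_0$ and $\operatorname{Lip}\Phi$, and not $C$, may depend on $Z$, $f$ and $G$.

*Proof.* **Construction.** For $n\ge4$, take $\Phi=F$ and put $\varepsilon\equiv0$.

For $n=3$ we have $Y=\mathbb H^3$. Take two independent samples $\theta,\theta'$, with Busemann gradients $u,u'$ at $y$. Put $\ell=|u-u'|$ and $\bar u=(u+u')/2$. The transformation law of the chordal metric is
$$\ell(y)=\ell(y_0)\,e^{-(B_\theta(y)+B_{\theta'}(y))/2}.$$
Let $\varepsilon=\min\{d(\cdot,G),\varepsilon_0\}$, lifted to $X$, where $\varepsilon_0\le1/4$ is a small absolute constant. Define $\Phi(x)$ as the minimum point of the proper function
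$$\Psi_x=\mathbb E\big[\tfrac12(B_\theta+B_{\theta'})+\varepsilon(x)\ell\big].$$
Differentiation and symmetry give
$$\nabla\Psi_x=\mathbb E[(1-\varepsilon\ell)u],\qquad \operatorname{Hess}\Psi_x\ge\tfrac12\big(I-\mathbb E[u\otimes u]\big)+\varepsilon\,\mathbb E[\ell\,\bar u\otimes\bar u].\tag{4.1}$$

In all dimensions, $\Phi(x)$ is a smooth function of $(p(x),\varepsilon(x))\in\ell^1\times\mathbb R$. So $\Phi$ is equivariant and Lipschitz, and it equals $F$ over $G$.

In the rest of this proof, evaluate $u$ and $H$ at $\Phi(x)$, and let $K$ be the Hessian there of the function being minimized. Let $\kappa$ be its least eigenvalue, with unit eigenvector $e$. Since $K\ge(I-H)/2$ and $\operatorname{tr}H=1$, all other eigenvalues are at least $1/4$. By cocompactness, $\inf_X\kappa>0$.

**Reduction to a linear statement.** If $d(x,x')\le r\le1$, then by (2.1) the increment of $(p,\varepsilon)$ has the form $Cr(\dot p,\dot\varepsilon)$, with $|\dot p_\gamma|\le p_\gamma(x)$ and $|\dot\varepsilon|\le1$. The derivative of the minimum point in the direction $(\dot p,\dot\varepsilon)$ lies in $K^{-1}\mathcal U$, where
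$$\mathcal U=\{\mathbb E[\beta u]:\ \beta\text{ a random variable with }|\beta|\le4\}.$$
We show that $K^{-1}\mathcal U$ is covered by $C\rho^{1-n}$ balls of radius $\rho$, for some $\rho\le1$ in $\{1,\sqrt\kappa,\kappa\}$.

This suffices. By cocompactness the Taylor remainder is $O(r^2)$ uniformly in $x$, so it is less than $r\rho$ for small $r$. Then $\Phi(B(x,r))$ is covered by $C\rho^{1-n}$ balls of radius $Cr\rho$.

If $\kappa$ is at least a fixed small constant $\kappa_0(n)$, take $\rho=1$. Assume from now on that $\kappa<\kappa_0$.

**The case $n\ge4$.** Here $\mathbb E[1-\langle u,e\rangle^2]\le\kappa$. Hence $K^{-1}\mathcal U$ lies within $C\sqrt\kappa$ of a segment of length $C/\kappa$. With $\rho=\sqrt\kappa$, it is covered by $C\rho^{-3}\le C\rho^{1-n}$ balls of radius $\rho$.

**The case $n=3$.** Suppose first that $x$ is within $\varepsilon_0$ of a point $x_0$ over $G$. The gradients and Hessians of $\Psi_x$ and $\Psi_{x_0}$ then differ by at most $C\varepsilon_0$ everywhere. By Lemma 2, $\Psi_{x_0}$ has Hessian at least $I/2$ at its minimum, and its third derivatives are bounded by $C$. For small $\varepsilon_0$, the two minimum points are therefore close, and $\kappa\ge1/8$. Taking $\kappa_0<1/8$ excludes this case.

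Thus $\varepsilon(x)=\varepsilon_0$, and (4.1) gives
$$\mathbb E[1-\langle u,e\rangle^2]\le2\kappa,\qquad\mathbb E[\ell\langle\bar u,e\rangle^2]\le C\kappa,\qquad\mathbb E[wu]=0,$$
where $w=w(\theta)\in[1/2,1]$ is the average of $1-\varepsilon\ell$ over $\theta'$.

Let $U_\pm$ be the events $\pm\langle u,e\rangle\ge1/2$. By the first relation, their union has probability at least $1-C\kappa$. By the $e$-component of the third, each has probability at least $1/10$. By the second, $\mathbb E[\ell;U_\pm\times U_\pm]\le C\kappa$. Fubini's theorem now gives unit vectors $a_\pm$ with
$$\pm\langle a_\pm,e\rangle\ge1/2,\qquad\mathbb E[|u-a_\pm|;U_\pm]\le C\kappa .$$
The third relation becomes $|c_+a_++c_-a_-|\le C\kappa$, where $c_\pm=\mathbb E[w;U_\pm]\ge1/20$. Thus $a_-$ is within $C\kappa$ of the line $\mathbb Ra_+$. Consequently every element of $\mathcal U$ has the form $sa_++z$, with $|s|\le C$ and $|z|\le C\kappa$.

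Put $b=K^{-1}a_+$. Then $|b|\le1/\kappa$ and $|\kappa b-\langle a_+,e\rangle e|\le4\kappa$. Also $K^{-1}z$ is within $C\kappa$ of a bounded multiple of $e$, and hence within $C\kappa$ of a bounded multiple of $\kappa b$. So $K^{-1}\mathcal U$ lies within $C\kappa$ of the segment $\{sb:|s|\le C\}$. It is covered by $C\kappa^{-2}$ balls of radius $\kappa$. ∎

**Lemma 4.** For every open $W\subset Z$ and every $t>0$,
$$\operatorname{vol}\Phi(W)\le C\operatorname{Vol}(W),\qquad\int_{SM}\mathcal H^1\big(W\cap\Phi^{-1}(c_v[0,t])\big)\,d\lambda\le\frac{Ct\operatorname{Vol}(W)}V .$$

*Proof.* If $c_v[0,t]$ meets a ball of radius $\rho\le\min\{1,t\}$, then $c_v|_{[0,2t]}$ spends time at least $\rho$ in the doubled ball. Since $\lambda$ is flow invariant, such $v$ have measure at most $Ct\rho^{n-1}/V$.

Cover $W$ by sets $A_i$ of diameter at most $s_i>0$, with $\sup s_i\to0$ and $\sum s_i^n\le C\mathcal H^n(W)+o(1)$. By Proposition 3, $\operatorname{vol}\Phi(A_i)\le Cs_i^n$. This gives the first estimate.

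Moreover, $c_v[0,t]$ meets $\Phi(A_i)$ with probability at most $Cts_i^{n-1}/V$. The integrand in the second estimate is at most the lower limit of
$$\sum_is_i\,\mathbf 1\{c_v[0,t]\cap\Phi(A_i)\ne\emptyset\}.$$
Apply Fatou's lemma. ∎

## 5. Proof of Theorem B

### 5.1. Two lemmas

The first lemma develops the pushing argument in Storm's proof of injectivity.

**Lemma 5.** Let $\Phi:Z\to M$ be essential, and let $c$ be an embedded geodesic arc with endpoints $a\neq b$. If $P=\Phi^{-1}(c)$ has finite $\mathcal H^1$-measure, it contains an injective path from $\Phi^{-1}(a)$ to $\Phi^{-1}(b)$.

*Proof.* A continuum of finite $\mathcal H^1$-measure is arcwise connected [AT, §4.4]. So it suffices to find a component of $P$ meeting both fibers.

Suppose there is none. Then $P$ is a disjoint union of compact sets $P_a\supset\Phi^{-1}(a)$ and $P_b\supset\Phi^{-1}(b)$. Choose disjoint open neighborhoods $O_a,O_b$ of these. Choose a closed topological ball $D$ containing $c$ in its interior, so thin that $\Phi^{-1}(D)\subset O_a\cup O_b$.

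On $\Phi^{-1}(D)\cap O_a$ the map misses $b$, so we can push it radially from $b$ to $\partial D$. On $\Phi^{-1}(D)\cap O_b$, push radially from $a$. These homotopies are stationary over $\partial D$, so they extend by the constant homotopy. The resulting map misses the interior of $D$, a contradiction. ∎

We will use that the length of an injective path equals the $\mathcal H^1$-measure of its image.

Also, almost every geodesic $c_v:\mathbb R\to M$ is injective. Indeed, a noninjective one lifts to a geodesic through $y$ and $\gamma y$, for some $y\in Y$ and $\gamma\neq1$. The tangent vectors to such geodesics form countably many smooth images of $Y\times\mathbb R$, and $n+1<2n-1$.

**Lemma 6.** Suppose $h\le h_0$, and let $\Phi:X\to Y$ be a continuous equivariant surjection. Lifting $c_v$ to $Y$, put
$$\Lambda_T(v)=\operatorname{dist}_X\big(\Phi^{-1}c_v(0),\Phi^{-1}c_v(T)\big).$$
Then $\liminf_{T\to\infty}T^{-1}\int\Lambda_T\,d\lambda\ge1$.

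*Proof.* Fix $0<\beta<1$ and $s>h$ with $s\beta<h_0$. Fix $y\in Y$, and take $R$ with $\Phi^{-1}(y)\subset B(o,R)$.

If $v\in S_yY$ and $\Lambda_T(v)\le\beta T$, then $c_v(T)\in\Phi(B(o,\beta T+R))$. By the definition of $h$, this set is covered by $O(e^{s\beta T})$ balls of a fixed radius. Each such ball covers a fraction $O(e^{-h_0T})$ of the sphere of radius $T$ about $y$. So the fraction of such $v$ tends to zero. Integrate in $y$, apply Fatou's lemma, and let $\beta\uparrow1$. ∎

### 5.2. The set $E$

We may assume that $\delta$ is smaller than a dimensional constant, since otherwise $E=\emptyset$ works. We may also assume $h<h_0$. To see this, multiply distances by $1+\delta$, which replaces $\delta$ by $C\delta$. The conclusions transfer back because
$$\omega(s+s')\le4\omega(s)+4\omega(s').\tag{5.1}$$

By (3.1),
$$\int_Z(1-J)\,d\operatorname{Vol}\le\delta V.\tag{5.2}$$
Hence there is a compact set $G$ of good points with $\operatorname{Vol}(Z\setminus G)\le C\delta V$. Since $dF$ is invertible at good points, we may take $G$ to be a finite disjoint union of compact pieces of charts, on each of which $F$ is bi-Lipschitz [Fe, 3.2.2].

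Let $\Phi$ be given by Proposition 3. It is onto, because $f$ is essential. Lemma 4 and the area formula give
$$\operatorname{vol}\Phi(Z\setminus G)\le C\delta V,\qquad\int_M\#\big(G\cap\Phi^{-1}(y)\big)\,dy\le(1+\delta)V.$$
So, outside a set of volume $C\delta V$, each point of $M$ has exactly one preimage, and this preimage lies in $G$. Choose a compact set $E$ of such points with $\operatorname{vol}(M\setminus E)\le C\delta V$.

The inverse $\sigma:E\to G$ is Lipschitz, and $\sigma_*\operatorname{vol}=J\operatorname{Vol}|_{\sigma(E)}\le\operatorname{Vol}$. Comparing total masses proves (1.1). It also shows that the open set $W=Z\setminus\sigma(E)$ has volume at most $C\delta V$.

### 5.3. Lengths of preimages

For $y\in E$ and $v\in S_yM$, put
$$j(y)=1-J(\sigma y),\qquad a(v)=|dF_{\sigma y}^{-1}v|.$$
Off $E$, put $j=0$ and $a=1$. By (5.2), $\int_Mj\le\delta V$.

Let $s_i$ be the singular values of $dF_{\sigma y}^{-1}$. Lemma 2 gives $(s_i-1)^2\le Cj$, and $\sum\log s_i=-\log J\le Cj$. Hence $\sum(s_i^2-1)\le Cj$. Since $a\le(1+a^2)/2$, the mean of $a$ over $S_yM$ is at most $1+Cj(y)$. Therefore
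$$\int a\,d\lambda\le1+C\delta,\qquad\int(a-1)^2\,d\lambda\le C\delta.\tag{5.3}$$

Define
$$b_t(v)=\mathcal H^1\big(W\cap\Phi^{-1}(c_v[0,t])\big),\qquad L_t(v)=\int_0^ta(\dot c_v)\,d\tau+b_t(v).$$
Lemma 4 and (5.3) give
$$\int b_t\,d\lambda\le C\delta t,\qquad\int L_t\,d\lambda\le(1+C\delta)t.\tag{5.4}$$

On $\{\tau:c_v(\tau)\in E\}$, the map $\sigma\circ c_v$ is Lipschitz. At each nonisolated point its metric speed is $\|dF^{-1}\dot c_v\|\le a(\dot c_v)$. Thus
$$\mathcal H^1\big(\Phi^{-1}(c_v[0,t])\big)\le L_t(v).\tag{5.5}$$
For almost every $v$, Lemma 5 gives a path in this preimage joining the end fibers. Since $c_v$ is injective, the path lifts to $X$ over any chosen lift of $c_v$. Hence
$$D_t\le L_t\quad\text{almost everywhere on }\Omega_t.\tag{5.6}$$

### 5.4. The preimages are almost minimizing

Let $\widehat D_t$ equal $D_t$ on $\Omega_t$ and $L_t$ elsewhere. Fix an integer $m\geq1$, and write $v_i=\dot c_v(it)$. We claim that, for almost every $v$,
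$$\Lambda_{mt}(v)\le\sum_{i=0}^{m-1}\widehat D_t(v_i).\tag{5.7}$$

Apply Lemma 5 to $c_v[0,mt]$, and lift the resulting injective path to $X$. If $v_i\in\Omega_t$, the fibers over $c_v(it)$ and $c_v((i+1)t)$ are single points. The path passes through each exactly once. By the intermediate value theorem, its part over $c_v[it,(i+1)t]$ is exactly the subpath between these two points.

Replace each such subpath by a geodesic of $X$, of length $D_t(v_i)$. By (5.5), the rest of the path has length at most $\sum_{v_i\notin\Omega_t}L_t(v_i)$. This proves (5.7).

Integrate (5.7), divide by $m$, and apply Lemma 6. We obtain $\int\widehat D_t\,d\lambda\ge t$. With (5.4), this gives
$$\int_{\Omega_t}(L_t-D_t)\,d\lambda\le C\delta t.\tag{5.8}$$
Finally, (5.1), (5.6) and Jensen's inequality give, almost everywhere on $\Omega_t$,
$$\omega\Big(\frac{D_t}t-1\Big)\le\frac Ct\Big(\int_0^t(a(\dot c_v)-1)^2\,d\tau+b_t+(L_t-D_t)\Big).$$
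Integrating and using (5.3), (5.4) and (5.8) proves (1.2). ∎

## 6. Proof of Theorem A(2)

If $Z'$ is $Z$ with distances multiplied by $1+\delta$, then
$$\Delta(Z,M)\le\Delta(Z',M)+\delta\operatorname{diam}M.\tag{6.1}$$
Also $\Delta\le1$. It therefore suffices to prove $\Delta^2\le C(M)\delta$ in the situation of §5.2, whose notation we keep.

Theorem B does not by itself control distances in the quotient $Z$. A short path in $X$ might join points whose images in $Y$ are very far apart. The next lemma excludes this. Tildes denote preimages in $Y$.

**Lemma 7.** For each $R>0$ there are $T=T(n,R)$ and a Borel set $E'\subset E$, with $\operatorname{vol}(E\setminus E')\le C(n,R)\delta V$, such that
$$y\in\tilde E',\quad y'\in\tilde E,\quad d_X(\sigma y,\sigma y')\le R\quad\Longrightarrow\quad d_Y(y,y')\le T.$$

*Proof.* Put $m=e^{-2h_0R}/3$ and $t=4/m$. Choose $\alpha=\alpha(n,R)>0$ with the following property. If the direction to $\theta$ makes an angle at most $2\alpha$ with a geodesic at time $0$, then it makes an angle at most $\pi/3$ at all times in $[0,t]$.

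Call $y\in\tilde E$ *exceptional* if $\mu_{\sigma y}(U)\ge m$ for some closed cap $U\subset\partial Y$ of angular radius $\alpha$ as seen from $y$. This is a closed, $\Gamma$-invariant condition. Let $E'$ be the image in $M$ of the other points of $\tilde E$.

*Exceptional points are rare.* Let $y$ and $U$ be as above. Let $v\in S_yY$ point into $U$, and assume that $c=c_v$ projects injectively to $M$. On $\mathcal I=\{\tau\in[0,t]:c(\tau)\in\tilde E\}$, define the Lipschitz function
$$\psi(\tau)=\mu_{\sigma c(\tau)}(U).$$
At nonisolated points of $\mathcal I$, (2.3), (2.4) and $\mathbb Eu=0$ give
$$\psi'\ge-h_0\,\mathbb E[\mathbf 1_U\langle u,\dot c\rangle]-C\sqrt j\ge\psi-C\sqrt j.$$
Here we used $-\langle u,\dot c\rangle\ge1/2$ on $U$, and $h_0\ge2$.

Across a gap $(\tau_1,\tau_2)$ of $\mathcal I$, Lemma 5 and the Lipschitz bound for $p$ give
$$|\psi(\tau_2)-\psi(\tau_1)|\le C\,\mathcal H^1\big(\Phi^{-1}(c(\tau_1,\tau_2))\big).$$
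These jumps sum to at most $Cb_t(v)$. So, for $\tau\in\mathcal I$,
$$\psi(\tau)\ge m+\int_{\mathcal I\cap[0,\tau]}\psi-C\int_0^t\sqrt{j\circ c}-Cb_t(v).\tag{6.2}$$

Put
$$\mathcal E(v)=\int_0^tj\circ c+b_t(v)+|[0,t]\setminus\mathcal I|.$$
Suppose $\mathcal E(v)$ is smaller than a suitable $c(n,R)>0$. Then the two error terms in (6.2) total at most $m/2$, and $|\mathcal I|\ge t/2$. It follows first that $\psi\ge m/2$ on $\mathcal I$, and then that $\psi(\max\mathcal I)\ge m/2+mt/4>1$. This is impossible.

Thus $\mathcal E\ge c(n,R)$ on a fixed fraction of the directions at almost every exceptional point. Since $\int\mathcal E\,d\lambda\le Ct\delta$, the volume bound follows.

*Other points have no distant shortcuts.* Let $y\ne y'$ satisfy the hypothesis of the implication. The barycenter of $\mu_{\sigma y'}$ is $F(\sigma y')=y'$. Let $U'$ consist of the $\theta$ whose direction at $y'$ makes an angle at least $\pi/3$ with the direction to $y$. Since $\mathbb Eu=0$, we have $\mu_{\sigma y'}(U')\ge1/3$. By (2.1), $\mu_{\sigma y}(U')\ge m$.

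Comparison with $\mathbb H^2$ shows that $U'$, seen from $y$, lies in a cap of radius $4e^{-d(y,y')}$. Since $y$ is not exceptional, $d(y,y')\le\log(4/\alpha)$. ∎

Apply Lemma 7 with $R=\operatorname{diam}M+1$, enlarging $T$ so that $T\ge\operatorname{diam}M$. For $(y,y')\in E'\times E$, fix a lift $\tilde y$ and put
$$\eta(y,y')=\max\big|d_X(\sigma\tilde y,\sigma\tilde y')-d_Y(\tilde y,\tilde y')\big|.$$
The maximum is over the lifts $\tilde y'$ of $y'$ within distance $T$ of $\tilde y$.

Suppose $\eta<1$. Using a nearest lift gives $d_Z(\sigma y,\sigma y')\le d_M(y,y')+\eta\le R$. By Lemma 7, a lift realizing $d_Z(\sigma y,\sigma y')$ is among those in the maximum. So also $d_Z(\sigma y,\sigma y')\ge d_M(y,y')-\eta$. In all cases,
$$\min\{1,|d_Z(\sigma y,\sigma y')-d_M(y,y')|\}\le\min\{1,\eta\}.$$

Bound the maximum by a sum, and integrate in polar coordinates in $Y$. Let $A(t)$ be the area of a sphere of radius $t$ in $Y$. Since $\min\{1,|D_t-t|\}^2\le(1+t^2)\,\omega(D_t/t-1)$, Theorem B gives
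$$\iint_{E'\times E}\min\{1,\eta\}^2\le C\delta V\int_0^T(1+t^2)A(t)\,dt\le C(M)\delta.$$

The measure $(\sigma,\mathrm{id})_*(\operatorname{vol}|_{E'})/\operatorname{Vol}(Z)$ has mass at least $1-C(M)\delta$. Its marginals are dominated by the two normalized volume measures, so it extends to a coupling. This coupling shows that $\Delta^2\le C(M)\delta$. ∎

*Proof of the Corollary.* Multiply distances by $h(g)/h_0\ge1$, and apply A(2) and (6.1). This gives the estimate. If $\Delta\to0$, then for every $m$ the law of the distance matrix of $m$ independent random points converges. This is equivalent to Gromov–Prokhorov convergence [GPW, Theorem 5]. ∎

## 7. Equality and sharpness

*Proof of A(3).* The "if" direction is immediate. Suppose $\operatorname{Vol}(Z)=V$. By A(2), $\Delta(Z,M)=0$, so $Z$ and $M$ have the same laws of distance matrices. These laws determine the support of a metric measure space up to isometry [Gr, §3½.5]. So there is an isometric embedding $\iota:M\to Z$ whose image has full measure.

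The map $f\circ\iota$ is essential. Otherwise, Borsuk's homotopy extension theorem and uniform approximation give a Lipschitz map $f'\simeq f$ such that $f'(\iota M)$ misses an open set. Since $f'(Z\setminus\iota M)$ is null, $f'$ would not be onto.

As explained in §1, $f\circ\iota$ lifts to an essential, $\pi_1$-surjective map from $M$ to a cover of $M$ of some finite degree $m$. The entropy of this lift is at most $h_0$, so A(1) gives $V\ge mV$. Thus $f\circ\iota$ is onto on $\pi_1$. The group $\Gamma$ is finitely generated and residually finite, hence Hopfian. So $f\circ\iota$ induces an automorphism, and by Mostow rigidity it is homotopic to an isometry.

After precomposing $\iota$ with the inverse of that isometry, we have $f\circ\iota\simeq\mathrm{id}$. Then $\iota$ lifts to an equivariant $1$-Lipschitz map $Y\to X$ whose image has full measure.

Put $d_t(v)=d_X(\iota c_v(0),\iota c_v(t))\le t$. The point $\iota(y)$ lies at uniformly bounded distance from the fiber $f^{-1}(y)\subset X$. Subadditivity and Lemma 6, applied to $f$, give
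$$\frac1t\int d_t\,d\lambda\ge\liminf_{i\to\infty}\frac1{it}\int d_{it}\,d\lambda\ge1.$$
By continuity, $d_t\equiv t$ for every $t$. Hence $\iota:Y\to X$ is isometric. If $\operatorname{Vol}$ has full support, then $\iota$ is onto. ∎

*Proof of A(4).* Let $g_0$ be the metric of $M$, and let $\varphi$ be a nonconstant Laplace eigenfunction. Let $g_\epsilon$ be the multiple of $e^{2\epsilon\varphi}g_0$ with entropy $h_0$.

For small $\epsilon$ the curvature is negative. So the volume entropy equals the topological entropy of the geodesic flow [Ma], which varies smoothly with the metric [KKPW]. Thus $g_\epsilon$ is a smooth family. By A(1) its volume is minimal at $\epsilon=0$, and so
$$\operatorname{Vol}(g_\epsilon)-V=O(\epsilon^2).$$

Since $\operatorname{Scal}_{g_0}<0$, the conformal variation formula shows that $\partial_\epsilon\operatorname{Scal}_{g_\epsilon}|_{\epsilon=0}$ is a positive multiple of $\varphi$ plus a constant. Let $m_\epsilon$ be normalized volume, and let $\chi\ge0$ be a nonzero smooth function supported in $(0,1)$. Normal coordinates give
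$$w_\epsilon(x):=\int\chi\Big(\frac{d_\epsilon(x,x')}r\Big)\,dm_\epsilon(x')=\frac{r^n}{\operatorname{Vol}(g_\epsilon)}\big(c_0-c_1r^2\operatorname{Scal}_{g_\epsilon}(x)+O(r^3)\big).$$
Here $c_0,c_1>0$, and the expansion may be differentiated in $\epsilon$. Fix $r$ small. Then $w_0$ is constant, while $\partial_\epsilon w_\epsilon|_{\epsilon=0}$ is not. Hence $\|w_\epsilon-w_0\|_{L^2(m_\epsilon)}\ge c'|\epsilon|$ for some $c'>0$ and all small $\epsilon$.

On the other hand, for any coupling $\pi$ of $m_\epsilon$ and $m_0$, and any $x,y$,
$$w_\epsilon(x)-w_0=\int\Big[\chi\Big(\frac{d_\epsilon(x,x')}r\Big)-\chi\Big(\frac{d_0(y,y')}r\Big)\Big]\,d\pi(x',y').$$
Since $\chi$ is bounded and Lipschitz, Jensen's inequality gives $\|w_\epsilon-w_0\|_{L^2(m_\epsilon)}\le C'\Delta((M,g_\epsilon),M)$. So $\Delta$ is at least a constant times $|\epsilon|$, while the deficit is $O(\epsilon^2)$. No exponent below $2$ is possible. ∎

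## References

- [AT] L. Ambrosio, P. Tilli, *Topics on Analysis in Metric Spaces*, Oxford, 2004.
- [Ba] D. Bate, *Purely unrectifiable metric spaces and perturbations of Lipschitz functions*, Acta Math. 224 (2020).
- [BW] D. Bate, J. Weigt, *Alberti representations and rectifiability of metric spaces*, arXiv:2501.02948.
- [BBCG] L. Bessières, G. Besson, G. Courtois, S. Gallot, *Differentiable rigidity under Ricci curvature lower bound*, Duke Math. J. 161 (2012).
- [BCG] G. Besson, G. Courtois, S. Gallot, *Entropies et rigidités des espaces localement symétriques de courbure strictement négative*, Geom. Funct. Anal. 5 (1995).
- [Bu] K. Butt, *Approximate rigidity of the marked length spectrum*, Math. Res. Rep. 4 (2023).
- [C+] C. Connell, X. Dai, J. Núñez-Zimbrón, R. Perales, P. Suárez-Serrato, G. Wei, *Volume entropy and rigidity for RCD-spaces*, arXiv:2411.04327.
- [Fe] H. Federer, *Geometric Measure Theory*, Springer, 1969.
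- [GPW] A. Greven, P. Pfaffelhuber, A. Winter, *Convergence in distribution of random metric measure spaces*, Probab. Theory Related Fields 145 (2009).
- [Gr] M. Gromov, *Metric Structures for Riemannian and Non-Riemannian Spaces*, Birkhäuser, 1999.
- [GKL] C. Guillarmou, G. Knieper, T. Lefeuvre, *Geodesic stretch, pressure metric and marked length spectrum rigidity*, Ergodic Theory Dynam. Systems 42 (2022).
- [Iv] S. Ivanov, *Volumes and areas of Lipschitz metrics*, St. Petersburg Math. J. 20 (2009).
- [Ka] A. Katok, *Entropy and closed geodesics*, Ergodic Theory Dynam. Systems 2 (1982).
- [KKPW] A. Katok, G. Knieper, M. Pollicott, H. Weiss, *Differentiability and analyticity of topological entropy for Anosov and geodesic flows*, Invent. Math. 98 (1989).
- [Ki] B. Kirchheim, *Rectifiable metric spaces: local structure and regularity of the Hausdorff measure*, Proc. Amer. Math. Soc. 121 (1994).
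- [Kn] G. Knieper, *Volume growth, entropy and the geodesic stretch*, Math. Res. Lett. 2 (1995).
- [Ma] A. Manning, *Topological entropy for geodesic flows*, Ann. of Math. 110 (1979).
- [Me] F. Mémoli, *Gromov–Wasserstein distances and the metric approach to object matching*, Found. Comput. Math. 11 (2011).
- [Ru] Y. Ruan, *The Cayley hyperbolic space and volume entropy rigidity*, arXiv:2203.14418.
- [So] A. Song, *Entropy and stability of hyperbolic manifolds*, arXiv:2302.07422.
- [St] P. Storm, *The barycenter method on singular spaces*, arXiv:math/0301087.
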